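\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Norm preserving extensions in the polydisc]{Norm preserving extension of holomorphic functions from subvarieties of the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a nonempty relatively polynomially convex subvariety of the tridisc. We show that every bounded holomorphic function on $V$ extends to the tridisc with the same norm if and only if $V$ is a holomorphic retract or is equivalent under an automorphism to the surface
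$$z_1+z_2+z_3=z_1z_2+z_2z_3+z_3z_1.$$
This surface is not a retract, so the theorem of Agler and McCarthy for the bidisc fails in dimension three. More generally, every convex $n$-gon gives a surface in the $n$-disc which has the extension property and is not a retract, whereas for $n\geq4$ there is no such relatively polynomially convex curve or hypersurface. As an application, every bounded symmetric domain of rank at least three contains a surface with the extension property which is not a retract.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a problem going back to Rudin \cite{R69}: from which subvarieties of the polydisc $\Delta^n$ can bounded holomorphic functions be extended without increasing their norms? A closed analytic subvariety $V$ of a domain $\Omega$ has the \emph{extension property} if each bounded holomorphic function $f$ on $V$ is the restriction of a holomorphic function $F$ on $\Omega$ with $\sup_\Omega|F|=\sup_V|f|$. An arbitrary subset $V$ has the \emph{polynomial extension property} if such an $F$ exists whenever $f$ is a polynomial. As is customary, we consider sets $V\subset\Delta^n$ that are \emph{relatively polynomially convex}, i.e., equal to the intersection of $\Delta^n$ with the polynomial hull of $\overline V$.

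If there is a holomorphic retraction $r:\Omega\to V$, then $F=f\circ r$ is a norm preserving extension. By Heath--Suffridge \cite{HS81}, the retracts of $\Delta^n$ are, up to a permutation of the coordinates, the graphs of holomorphic maps $\Delta^k\to\Delta^{n-k}$. In the bidisc there are no other examples, by the following theorem of Agler--McCarthy \cite{AM03}.

\begin{Thm}\label{AM}
A nonempty relatively polynomially convex subset of $\Delta^2$ with the polynomial extension property is a retract.
\end{Thm}

Kosi\'nski--McCarthy \cite{KM19} obtained the same conclusion for balls, and Agler--Lykova--Young \cite{ALY19} showed that it fails for the symmetrized bidisc. For $\Delta^n$ with $n\geq 3$, only partial results are known to us. We refer to Guo--Huang--Wang \cite{GHW08} for results under additional hypotheses. Kosi\'nski--McCarthy \cite{KM20} proved the analogue of Theorem~\ref{AM} for curves in $\Delta^3$ that are algebraic or have polynomially convex projections, and Maciaszek \cite{M} treated algebraic curves in $\Delta^n$. For surfaces, the work in \cite{KM20} and that of Kosi\'nski--Zwonek \cite{KZ21} led to the test case
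$$\K=\{z\in\Delta^3: z_1+z_2+z_3=z_1z_2+z_2z_3+z_3z_1\}.$$
This surface is not a retract, but its Carath\'eodory distance is the restriction of that of $\Delta^3$ (\cite{KZ21}). Among algebraic subsets of $\Delta^3$ it is the only such set up to isomorphism (\cite{KM}). The condition on distances is the two point case of the extension property. To our knowledge, it has remained open whether $\K$ has the extension property, and whether Theorem~\ref{AM} holds in any dimension $n\geq3$.

We answer both questions and solve the problem in the tridisc, with no assumption of algebraicity.

\begin{Thm}\label{main}
For a nonempty relatively polynomially convex set $V\subset\Delta^3$, the following are equivalent.
\begin{enumerate}
\item $V$ has the polynomial extension property.
\item $V$ is an analytic subvariety with the extension property.
\item $V$ is a retract or the image of $\K$ under an automorphism of $\Delta^3$.
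\end{enumerate}
\end{Thm}

A nonempty relatively polynomially convex set with the polynomial extension property will be called an \emph{extension set}. It is always an analytic subvariety (Lemma~\ref{analytic}). In higher dimensions we prove the following.

\begin{Thm}\label{higher}
\leavevmode
\begin{enumerate}
\item Each convex $n$-gon $T$, $n\geq3$, determines a smooth connected algebraic surface $V_T\subset\Delta^n$ which has the extension property and is not a retract. No projection of $V_T$ omitting one coordinate is closed in $\Delta^{n-1}$.
\item If $n\geq4$, then every extension set $V\subset\Delta^n$ with $\dim V\leq1$ or $\dim V\geq n-1$ is a retract.
\end{enumerate}
\end{Thm}

We remark that the last assertion in (1) shows that $V_T$ is not a graph over $\K$ when $n\geq4$. By (2), $\K\times\Delta$ does not have the extension property, although both factors do. We do not classify the extension sets of dimension between $2$ and $n-2$.

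\begin{Cor}\label{cor}
Every bounded symmetric domain of rank at least three contains a smooth connected closed complex surface which has the extension property and is not a retract.
\end{Cor}

Our method for the classification is modelled on Kim's study of the rationality of proper maps between bounded symmetric domains \cite{K23}, which builds on Mok--Tsai \cite{MT92}. There one passes to a moduli space of totally geodesic subspaces, in which the members attached to a Shilov boundary point form a maximal totally real family. Curves of degree two show that a low order jet controls the whole family, and rationality is recovered through the universal family. We use this scheme, but none of the theorems of \cite{K23}, for the totally geodesic discs of $\Delta^n$ with boundary in the Shilov boundary. An extension hypersurface which is not a retract contains many such discs. The differential of the resulting moduli map takes values in real polynomials of degree two, and this produces an algebraic equation for the hypersurface.

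To construct extensions we use a second moduli map, which sends a nonreal point of $\PP^2$ to the real line through it. The surface $V_T$ is the preimage of a convex set under this map. Agler's duality \cite{A90} reduces the extension problem to a matrix inequality, to which we attach a determinantal curve. The use of such curves comes from the theory of Liv\v sic \cite{LKMV95} and from the distinguished varieties of Agler--McCarthy \cite{AM05}; see also Pal--Shalit \cite{PS14}. The moduli map shows that one half of the curve lies in $V_T$, and the problem becomes one in a single variable.

The paper is arranged as follows. Section 2 introduces the two moduli spaces and the surfaces $V_T$. Section 3 establishes the extension property of $V_T$. In Section 4 we study discs in extension sets, and treat curves and graphs. In Section 5 we identify the remaining hypersurfaces. Section 6 contains the proofs of Theorem~\ref{main}, Theorem~\ref{higher} and Corollary~\ref{cor}.

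\section{Preliminaries}

We write $\T=\partial\Delta$, $\HH$ for the upper half plane and $d$ for the Poincar\'e distance. We identify $\Delta^n$ with $\HH^n$ by M\"obius maps in the factors whenever this is convenient. For $\omega=e^{2\pi i/3}$, the map $w=(\omega+z)/(1+\omega z)$ takes $\Delta$ onto $\HH$, and
$$\prod_{j=1}^3(\omega+z_j)-\prod_{j=1}^3(1+\omega z_j)=(\omega^2-\omega)\Big(\sum_jz_j-\sum_{j<k}z_jz_k\Big).$$
Thus in half plane coordinates
\begin{equation}\label{K}
\K=\{w\in\HH^3:w_1w_2w_3=1\}.
\end{equation}

\subsection{Diagonal discs}
A \emph{diagonal disc} is a map $\gamma=(m_1,\ldots,m_n):\Delta\to\Delta^n$ with all $m_j\in\Aut(\Delta)$, or its image. Normalizing $m_1={\rm id}$, we identify the moduli space of diagonal discs with $\Aut(\Delta)^{n-1}$. It is a maximal totally real submanifold of $PSL(2,\C)^{n-1}$. In half plane coordinates, its tangent space at the identity consists of the $(n-1)$-tuples of real polynomials of degree at most two.

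A nonzero vector $v$ at $p$ is \emph{balanced} if $|v_j|/(1-|p_j|^2)$ is independent of $j$. Such a vector is tangent to a unique diagonal disc, which depends smoothly on $(p,v)$.

\subsection{Extension sets}
The following facts are standard (cf. \cite{KM20}).

\begin{Lem}\label{analytic}
Let $V\subset\Delta^n$ be an extension set. Then $V$ is a closed analytic subvariety, and $f|_V$ has a norm preserving extension for every $f$ holomorphic near $\overline\Delta{}^n$. The images of $V$ under $\Aut(\Delta^n)$ are extension sets.
\end{Lem}

\begin{proof}
For $a\in\Delta^n\setminus V$, choose a polynomial $g$ with $|g(a)|>\sup_V|g|$, and a norm preserving extension $G$ of $g|_V$. Then $g-G$ vanishes on $V$ but not at $a$. So $V$ is the common zero set of a family of holomorphic functions. A function holomorphic near $\overline\Delta{}^n$ is a uniform limit of polynomials on $\overline\Delta{}^n$, and Montel's theorem gives the second assertion. Such functions may therefore replace polynomials in both conditions defining an extension set. They form a class invariant under $\Aut(\Delta^n)$.
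\end{proof}

\subsection{Surfaces associated with convex polygons}
Let $t_1,\ldots,t_n\in\R^3$ be the vertices of a convex polygon $T$ in an affine plane not containing $0$. In this subsection we also allow a segment, for which $n=2$. For $t,x,y\in\C^3$ put
$$[t;x,y]=\frac1{2i}\det(t,\bar y,x).$$
This is complex linear in $t$, and is a Hermitian form in $(x,y)$ when $t$ is real. If $x=a+ib$ with $a,b\in\R^3$, then $[t;x,x]=\det(t,a,b)$. So for a nonreal point $[x]\in\PP^2$, the linear form $[\,\cdot\,;x,x]$ is an equation of the real line through $[x]$. It is determined by $[x]$ up to a positive factor. Define
$$M_T=\{[x]\in\PP^2:[t_j;x,x]>0,\ j=1,\ldots,n\}.$$
The map $x\mapsto[\,\cdot\,;x,x]$, restricted to those $x$ for which $a,b$ are independent, is a fiber bundle over the nonzero real linear forms with fiber $SL(2,\R)$. The forms that are positive at every $t_j$ make up a nonempty open convex cone. Hence $M_T$ is a nonempty connected open set.

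Choose real linear forms $\alpha_j,\beta_j$ with
$$\det(t_j,y,x)=\beta_j(y)\alpha_j(x)-\alpha_j(y)\beta_j(x),$$
and put $w_j=\alpha_j/\beta_j$. This is the projection of $\PP^2$ from $[t_j]$. Since $[t_j;x,x]=\Im(\alpha_j(x)\overline{\beta_j(x)})$, a point lies in $M_T$ if and only if every $w_j$ is defined there and has its value in $\HH$. Set
$$V_T=w(M_T)\subset\HH^n,\qquad w=(w_1,\ldots,w_n).$$
The disc coordinates $z_j=(w_j-i)/(w_j+i)$ satisfy
\begin{equation}\label{cayley}
1-z_j(x)\overline{z_j(y)}=\frac{4\,[t_j;x,y]}{(\alpha_j+i\beta_j)(x)\,\overline{(\alpha_j+i\beta_j)(y)}}.
\end{equation}
If $t_1,t_2,t_3$ is the standard basis, we may take $w=(x_3/x_2,\,x_1/x_3,\,x_2/x_1)$. Then $V_T=\K$ by \eqref{K}.

\begin{Lem}\label{VT}
The map $w:M_T\to\HH^n$ is a proper embedding, and $V_T$ is the intersection of $\HH^n$ with an algebraic surface. If $n\geq3$, no projection of $V_T$ omitting one coordinate is closed in $\HH^{n-1}$, and $V_T$ is not a retract.
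\end{Lem}

\begin{proof}
The map $(w_1,w_2)$ is an injective immersion off the line through $[t_1]$ and $[t_2]$. This line misses $M_T$, since $w_1$ is a real constant or $\infty$ on it. Suppose $w(x^k)$ converges in $\HH^n$ and $x^k\to x$ in $\PP^2$. For some $j$ we have $x\neq[t_j]$, and then $w_j(x)\in\HH$. So $x$ is not real, all the $w_j$ are defined at $x$, and $x\in M_T$. Thus $w$ is proper. The same argument shows that $V_T$ is the intersection of $\HH^n$ with the closure of the image of the rational map $w$, which is an algebraic surface.

Let $T'$ be obtained by deleting the vertex $t_k$. Some real linear form is negative at $t_k$ and positive at the other vertices, so $M_T\subsetneq M_{T'}$. The projection of $V_T$ omitting $w_k$ is therefore a nonempty proper open subset of the connected surface $V_{T'}$, and is not closed. Hence $V_T$ is not a graph over $\HH^2$ for any choice of two coordinates. By \cite{HS81} it is not a retract.
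\end{proof}

\section{Induced matrix pencils}

In this section $f$ is a holomorphic function on $M_T$ with $|f|\leq1$. The main step is the following lemma.

\begin{Lem}\label{pencil}
Let $x_1,\ldots,x_N\in\C^3$ represent points of $M_T$, and put $f_k=f([x_k])$. Let $R$ be a Hermitian $N\times N$ matrix such that $\big([t_j;x_k,x_l]R_{kl}\big)_{k,l}$ is positive definite for every $j$. Then $\big((1-f_k\bar f_l)R_{kl}\big)_{k,l}$ is positive semidefinite.
\end{Lem}

\begin{proof}
After applying an element of $SL(3,\R)$ we may assume $t_1=(0,0,1)$. Each point of $M_T$ then has a representative $(1,\lambda,\mu)$ with $\lambda\in\HH$, and we regard $f$ as a function of $(\lambda,\mu)$. Rescaling the $x_k$ does not affect the hypothesis, so we take $x_k=(1,\lambda_k,\mu_k)$.

For $t\in\C^3$, define a sesquilinear form on $\C^N$, linear in its first argument, by
$$\sigma_t(e_k,e_l)=[t;x_k,x_l]R_{kl}.$$
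It is linear in $t$, Hermitian for real $t$, and positive definite for $t=t_1,\ldots,t_n$. Give $\C^N$ the inner product $\langle\,,\rangle=\sigma_{t_1}$, so that
\begin{equation}\label{gram}
\langle e_k,e_l\rangle=\frac{\lambda_k-\bar\lambda_l}{2i}R_{kl}.
\end{equation}
There are self-adjoint operators $A,B$ with
$$\sigma_{(1,\lambda,\mu)}(u,v)=\langle(\mu-A-\lambda B)u,v\rangle.$$
Since $[x_k;x_k,x_l]=0$ for all $l$, we have
\begin{equation}\label{eigen}
(A+\lambda_kB)e_k=\mu_ke_k.
\end{equation}

We claim that if $\lambda\in\HH$ and $\mu$ is any eigenvalue of $A+\lambda B$, then $x=(1,\lambda,\mu)$ represents a point of $M_T$. Let $v$ be a unit eigenvector. The real linear form $t\mapsto\sigma_t(v,v)$ vanishes at $x$, and hence at $\bar x$. So does the form $[\,\cdot\,;x,x]$. Since $x$ and $\bar x$ are independent, the two forms are proportional. Evaluating at $t_1$ gives
$$[t;x,x]=(\Im\lambda)\,\sigma_t(v,v).$$
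The right side is positive at each $t_j$, which proves the claim.

By the claim, the holomorphic functional calculus defines a holomorphic operator valued function
$$\Phi(\lambda)=f(\lambda,A+\lambda B),\qquad\lambda\in\HH.$$
By \eqref{eigen}, $\Phi(\lambda_k)e_k=f_ke_k$.

Next we show that $\|\Phi\|\leq1$. Let $\lambda_0\in\R$. Rellich's theorem \cite[Chapter II, Theorem 6.1]{Ka76} gives, on a complex neighborhood of $\lambda_0$, a decomposition
$$A+\lambda B=\sum_s\kappa_s(\lambda)P_s(\lambda).$$
Here the $\kappa_s$ are holomorphic functions, and the $P_s$ are holomorphic, mutually annihilating projections with sum $I$, which are orthogonal for real $\lambda$. For $\lambda\in\HH$ near $\lambda_0$ we have $\Phi(\lambda)=\sum_sf(\lambda,\kappa_s(\lambda))P_s(\lambda)$. Therefore
$$\|\Phi(\lambda)\|\leq1+\sum_s\|P_s(\lambda)-P_s(\lambda_0)\|,$$
and $\limsup_{\lambda\to\lambda_0}\|\Phi(\lambda)\|\leq1$. The same holds at $\lambda_0=\infty$, by Rellich's theorem for $B+\lambda^{-1}A$ in the variable $\lambda^{-1}$. The maximum principle gives $\|\Phi\|\leq1$.

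The Pick kernel of a contractive holomorphic matrix function on $\HH$ is positive. That is, for all vectors $v_k$,
$$\sum_{k,l}\frac{2i}{\lambda_k-\bar\lambda_l}\Big(\langle v_k,v_l\rangle-\langle\Phi(\lambda_k)v_k,\Phi(\lambda_l)v_l\rangle\Big)\geq0.$$
Taking $v_k=c_ke_k$ and using \eqref{gram}, we obtain $\sum c_k\bar c_l(1-f_k\bar f_l)R_{kl}\geq0$.
\end{proof}

The passage from Lemma~\ref{pencil} to an extension is Agler's argument \cite{A90}. We include it for completeness.

\begin{Pro}\label{ext}
$V_T$ has the extension property.
\end{Pro}

\begin{proof}
Take finitely many points $[x_k]\in M_T$ and write $z^k=z(x_k)\in\Delta^n$. Let $\mathcal C$ be the convex cone of matrices
$$\Big(\sum_{j=1}^n(1-z_j^k\bar z_j^l)\Gamma^j_{kl}\Big)_{k,l},\qquad\Gamma^1,\ldots,\Gamma^n\geq0.$$
It is closed, because the diagonal of such a matrix bounds the $\Gamma^j$.

Suppose $(1-f_k\bar f_l)\notin\mathcal C$. By separation there is a Hermitian matrix $R$ with
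$$\sum_{k,l}(1-f_k\bar f_l)R_{kl}<0,\qquad\sum_{k,l}C_{kl}R_{kl}\geq0\quad(C\in\mathcal C).$$
Taking one $\Gamma^j$ of rank one and the others zero, we see that each matrix $\big((1-z_j^k\bar z_j^l)R_{kl}\big)$ is positive semidefinite. Replacing $R$ by $R+\varepsilon I$ with small $\varepsilon>0$ makes these matrices positive definite and keeps the first inequality. By \eqref{cayley}, this contradicts Lemma~\ref{pencil}.

Hence $(1-f_k\bar f_l)\in\mathcal C$. Write the $\Gamma^j$ as Gram matrices. We get a finite dimensional Hilbert space $E=\bigoplus_jE_j$ and vectors $u_k\in E$ such that, with $Z(z)=\bigoplus_jz_jI_{E_j}$,
$$1+\langle Z(z^k)u_k,Z(z^l)u_l\rangle=f_k\bar f_l+\langle u_k,u_l\rangle.$$
So some unitary operator $\left(\begin{smallmatrix}a&b\\c&D\end{smallmatrix}\right)$ on $\C\oplus E$ sends $(1,Z(z^k)u_k)$ to $(f_k,u_k)$ for all $k$. For $z\in\Delta^n$ put
$$u(z)=(I-DZ(z))^{-1}c,\qquad F(z)=a+bZ(z)u(z).$$
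Then $F(z^k)=f_k$ and $1-|F|^2=\|u\|^2-\|Zu\|^2\geq0$. Letting the finite sets increase to a dense subset of $M_T$ and applying Montel's theorem, we obtain an extension of $f$ bounded by $1$.
\end{proof}

\section{Structure of extension sets}

Throughout this section $V\subset\Delta^n$ is an extension set and $n\geq2$.

\subsection{Discs in extension sets}
For $p\neq q$ in $\Delta^n$, let $J(p,q)$ be the set of indices $j$ for which $d(p_j,q_j)$ is maximal. For $i,j\in J(p,q)$, there is a unique $m_{ij}\in\Aut(\Delta)$ sending $p_i,q_i$ to $p_j,q_j$. Put
$$L(p,q)=\{z\in\Delta^n:z_j=m_{ij}(z_i)\text{ for all }i,j\in J(p,q)\}.$$
Part (2) of the next lemma is known; see \cite{AM03}, its appendix by Thomas, and \cite{KM20}. Part (1) refines that argument, and allows us to dispense with algebraicity for curves.

\begin{Lem}\label{disc}
\leavevmode
\begin{enumerate}
\item If $p\neq q$ lie in $V$, then neither is an isolated point of $V\cap L(p,q)$.
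\item A diagonal disc which meets $V$ in two points, or is tangent to $V$ at a smooth point, is contained in $V$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Write $J=J(p,q)$. We may assume $p=0$ and $q_j=t=\max_k|q_k|$ for $j\in J$. Put
$$\rho=\frac1{|J|}\sum_{j\in J}z_j,\qquad X=\overline V\cap\{|\rho|=1\}.$$
On $X$ the coordinates $z_j$, $j\in J$, are equal and unimodular. So the polynomial hull $\widehat X$ satisfies $\widehat X\cap\Delta^n\subset V\cap L(p,q)$.

Suppose $q\notin\widehat X$. Then there is a polynomial $g$ with $g(q)=0$ and $\Re g<0$ on $X$. On the compact set $\overline V\cap\{\Re g\geq0\}$ we have $|\rho|<1$. Hence $f=\rho e^{\varepsilon g}$ satisfies $\max_{\overline V}|f|<1$ for small $\varepsilon>0$. By Lemma~\ref{analytic}, $f|_V$ has an extension $F$ with $\sup|F|<1$. But $F(0)=0$ and $F(q)=t$, contradicting the Schwarz lemma.

Thus $q\in\widehat X\setminus X$. If $q$ were isolated in $\widehat X$, the Oka--Weil theorem would give a polynomial close to $1$ at $q$ and close to $0$ on $X$, which is impossible. The assertion for $p$ follows by symmetry.

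(2) We may assume that the disc is $\zeta\mapsto(\zeta,\ldots,\zeta)$ and that one of the given points is $0$. Define $\rho$ and $X$ with $J=\{1,\ldots,n\}$. In the case of two points, we have just seen that $\widehat X$ meets $\Delta^n$. In the tangent case $0\in\widehat X$. Otherwise the same construction with $g(0)=0$ gives $F$ with $\sup|F|<1$, $F(0)=0$ and $dF_0(1,\ldots,1)=1$, again contradicting the Schwarz lemma. Now $X$ lies in the boundary circle of the disc, and proper closed subsets of a circle are polynomially convex. So $X$ is the whole circle, and the disc lies in $\widehat X\cap\Delta^n\subset V$.
\end{proof}

\subsection{Curves}

\begin{Pro}\label{curve}
If $\dim V\leq1$, then $V$ is a retract.
\end{Pro}

\begin{proof}
Suppose $V$ is not a point. By Lemma~\ref{disc}(1) it has no isolated points. Let $C,C'$ be irreducible components of $V$, possibly equal. Let $P$ be the set of pairs $(p,q)\in C\times C'$ of distinct smooth points of $V$. It is connected and dense in $C\times C'$, and is covered by the relatively closed sets
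$$P_i=\{(p,q)\in P:i\in J(p,q)\}.$$
If $(p,q)\in P_i\cap P_j$, then $z_j=m_{ij}(z_i)$ on $C\cup C'$ by Lemma~\ref{disc}(1), and so $P_i=P_j$. By connectedness there is an index $i$, depending on $C$ and $C'$, such that
\begin{equation}\label{dominant}
d(p_i,q_i)=\max_jd(p_j,q_j),\qquad(p,q)\in C\times C'.
\end{equation}

Take $C'=C$. Then $z_i:C\to\Delta$ is an isometry for the distance $\max_jd(p_j,q_j)$, for which $C$ is complete. Its image is closed, and is open by the open mapping theorem. So it is a homeomorphism onto $\Delta$. The inverse is holomorphic off a discrete set, hence everywhere. Thus each component is a graph over one coordinate.

Suppose there is a second component $C'$. We may assume $0\in C'\setminus C$. Parametrize $C$ by $g:\Delta\to\Delta^n$ with $g_i(\zeta)=\zeta$. By \eqref{dominant} for $C\times C'$, there is $k$ with $|g_k|=\max_j|g_j|$. Then $g_k$ has no zeros and $|1/g_k(\zeta)|\leq1/|\zeta|$. The maximum principle gives $|g_k|\geq1$, a contradiction. Hence $V=C$.
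\end{proof}

\subsection{Hypersurfaces}
We say that a holomorphic function $h$ on $\Delta^n$ satisfies \emph{condition} (D) if, for each diagonal disc $\gamma$, either $h\circ\gamma\equiv0$ or $h\circ\gamma$ has at most one zero counted with multiplicity.

\begin{Lem}\label{smooth}
If $\dim V=n-1$, then $V$ is connected and $V=\{h=0\}$, where $h$ satisfies {\rm(D)} and $dh\neq0$ on $V$.
\end{Lem}

\begin{proof}
Let $S$ be an irreducible component of dimension $n-1$. The second Cousin problem is solvable on $\Delta^n$, so there is a holomorphic function $h$ whose divisor is $S$.

Suppose $V\neq S$. We may assume $0\in V\setminus S$. Let $r>0$ be the least number for which $r\overline\Delta{}^n$ meets $S$. For $s<r$, the minimum of $|h|$ on $s\overline\Delta{}^n$ is attained on $s\T^n$. Letting $s\to r$, we find $v^0\in\T^n$ with $h(rv^0)=0$. By Hurwitz's theorem the diagonal disc $\Delta v$ meets $S$ for all $v\in\T^n$ near $v^0$. It also contains $0$, so it lies in $V$ by Lemma~\ref{disc}(2). Thus $V$ contains an open piece of the maximal totally real manifold $\frac12\T^n$. This forces $V=\Delta^n$, a contradiction. Hence $V=S$.

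Now take any point of $V$ and move it to $0$. Choose $v\in\T^n$ with $h(\zeta v)\not\equiv0$, and let $k$ be the order of this function at $\zeta=0$. For a smooth point $q$ of $V$ close to $0$, put
$$\gamma_q(\zeta)=\Big(\frac{\zeta v_j+q_j}{1+\bar q_j\zeta v_j}\Big)_{j=1}^n.$$
By Hurwitz's theorem, $h\circ\gamma_q$ is not identically zero and has $k$ zeros near $0$, counted with multiplicity. By Lemma~\ref{disc}(2), its only zero is a simple one at $0$. So $k=1$ and $dh(0)\neq0$. Thus $V$ is smooth, and Lemma~\ref{disc}(2) gives (D).
\end{proof}

For a holomorphic function $h$ on a polydisc put
$$b_j=(1-|z_j|^2)\,|\partial h/\partial z_j|.$$
These quantities are invariant under automorphisms of the factors. A zero of $h$ is \emph{polygonal} if at that point $b_j<\sum_{k\neq j}b_k$ for every $j$.

\begin{Lem}\label{graph}
Let $V$ and $h$ be as in Lemma~\ref{smooth}. If $h$ has no polygonal zero, then $V$ is a retract.
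\end{Lem}

\begin{proof}
The closed sets $E_j=\{p\in V:b_j\geq\sum_{k\neq j}b_k\}$ cover $V$. Suppose $p\in E_i\cap E_j$ with $i\neq j$. Then $b_i=b_j>0$ at $p$, and the other $b_k$ vanish there. We may assume $p=0$ and $T_0V=\{z_i=z_j\}$. By (D), $h$ vanishes on $\Delta v$ for all $v\in\T^n$ with $v_i=v_j$. It therefore vanishes on $\{z_i=z_j\}$, and $V$ is this retract.

Otherwise the $E_j$ are disjoint, and by connectedness we may assume $V=E_n$. The projection $\pi:V\to\Delta^{n-1}$ omitting $z_n$ is then locally biholomorphic, and tangent vectors of $V$ satisfy
$$\frac{|v_n|}{1-|z_n|^2}\leq\max_{j<n}\frac{|v_j|}{1-|z_j|^2}.$$
Since $V$ is closed in $\Delta^n$, the pullback by $\pi$ of the product Poincar\'e metric is complete. So $\pi$ is a covering, hence biholomorphic, and $V$ is a graph.
\end{proof}

\section{Moduli maps and rationality}

\subsection{Polygonal zeros in the tridisc}

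\begin{Pro}\label{rational}
Let $h$ be a holomorphic function on $\Delta^3$ satisfying {\rm(D)}, and let $p^0$ be a polygonal zero. Then near $p^0$ the set $\{h=0\}$ coincides with the image of $\K$ under an automorphism of $\Delta^3$.
\end{Pro}

\begin{proof}
We work in $\HH^3$. Let $U$ be a small neighborhood of $p^0$ in $\{h=0\}$. It is a smooth surface consisting of polygonal zeros. At $p\in U$, put $a_j=(\Im p_j)\,\partial_jh(p)$. The balanced tangent directions of $U$ at $p$ correspond to the solutions $u\in\T^3$ of $\sum a_ju_j=0$, up to a common factor. The $|a_j|$ are the sides of a nondegenerate triangle. So there are exactly two such directions, one for each orientation, and they depend smoothly on $p$. By (D), $h$ vanishes on the corresponding diagonal discs $\gamma_p^+$ and $\gamma_p^-$. We obtain two smooth moduli maps $p\mapsto\gamma_p^\pm$.

Write
$$\gamma_p^+(\zeta)=(\zeta,m_2(p;\zeta),m_3(p;\zeta)).$$
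We may assume $\gamma^+_{p^0}$ is the disc $\delta(\zeta)=(\zeta,\zeta,\zeta)$, and $p^0=\delta(\zeta_0)$. Choose $v\in T_{p^0}U$ not tangent to $\delta$. The derivatives of $(m_2,m_3)$ at $p^0$ in the real directions $v$ and $iv$ are pairs $X=(X_2,X_3)$ and $Y=(Y_2,Y_3)$ of real polynomials of degree at most two. Differentiating $m_j(p;p_1)=p_j$ gives
\begin{equation}\label{XY}
X(\zeta_0)=(v_2-v_1,v_3-v_1)\neq0,\qquad Y(\zeta_0)=iX(\zeta_0).
\end{equation}
Differentiating $h(\gamma_p^+(\zeta))=0$ in $\zeta$ and in $p$ gives, along $\delta$,
\begin{equation}\label{conormal}
\partial_1h+\partial_2h+\partial_3h=0,\qquad X_2\partial_2h+X_3\partial_3h=Y_2\partial_2h+Y_3\partial_3h=0.
\end{equation}
Since $dh\neq0$ near $p^0$, it follows that $X_2Y_3=X_3Y_2$. So $X=\xi\nu$ and $Y=\eta\nu$, where $\xi,\eta$ are real polynomials and $\nu=(\nu_2,\nu_3)$ is a coprime pair of real polynomials. By \eqref{XY}, $\eta(\zeta_0)=i\xi(\zeta_0)\neq0$, so $\xi$ and $\eta$ are not both constant. Therefore $\nu_2$ and $\nu_3$ have degree at most one.

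By \eqref{conormal}, the gradient of $h$ at $\delta(\zeta)$, for $\zeta$ near $\zeta_0$, is a nonzero multiple of
$$\ell(\zeta)=(\nu_2-\nu_3,\ \nu_3,\ -\nu_2)(\zeta).$$
The $\ell_j$ are real affine functions with sum zero, and the $|\ell_j(\zeta_0)|$ satisfy the strict triangle inequalities. Hence any two of the $\ell_j$ are linearly independent, so their zeros in $\R\cup\{\infty\}$ are distinct. Permute the coordinates and apply one automorphism of $\HH$ to all three, so that these zeros become $0,1,\infty$. Up to a factor, we then have $\ell(\zeta)=(\zeta,1-\zeta,-1)$.

Consider the real polynomial
$$H(w)=w_2(1-w_3)-w_3(1-w_1).$$
It vanishes on $\delta$, and its gradient along $\delta$ is $\ell$. Thus $H|_U$ and its differential vanish at each point $p$ of $\delta$ near $p^0$. Since $H$ has degree one in each variable, $H\circ\gamma_p^-$ becomes a real polynomial of degree at most three after clearing denominators. This polynomial has a double zero in $\HH$, and hence another at the conjugate point. So $H\circ\gamma_p^-\equiv0$.

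The disc $\gamma^-_{p^0}$ is transverse to $\delta$ in $U$. By the inverse function theorem, the discs $\gamma_p^-$ with $p\in\delta$ near $p^0$ cover a neighborhood of $p^0$ in $U$. Hence $H$ vanishes there. Finally, $H=0$ is equivalent to
$$(w_1-1)\cdot\frac{-1}{w_2}\cdot\frac{w_3}{1-w_3}=1,$$
and each factor is an automorphism of $\HH$. By \eqref{K}, the smooth surface $\{H=0\}$ is an image of $\K$.
\end{proof}

\subsection{Polygonal zeros in higher dimensions}

\begin{Pro}\label{product}
Let $n\geq3$, and let $V$ and $h$ be as in Lemma~\ref{smooth}. If $h$ has a polygonal zero, then $V$ is the image of $\K\times\Delta^{n-3}$ under an automorphism of $\Delta^n$.
\end{Pro}

\begin{proof}
Both sets are connected closed complex submanifolds, so it suffices to identify them near one point. For $n=3$ this is Proposition~\ref{rational}. Let $n\geq4$.

Move a polygonal zero to $0$, and order the coordinates so that $b_1\geq\cdots\geq b_n$ there. Then $b_3>0$. As $v_3,\ldots,v_n$ range over $\T$, the number $|\sum_{j\geq3}v_j\partial_jh(0)|$ ranges over an interval. Its maximum is $\sum_{j\geq3}b_j>b_1-b_2$. Its minimum is at most $b_3-b_4+b_5-\cdots\leq b_3<b_1+b_2$. After rotating the coordinates, we may therefore assume
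\begin{equation}\label{triangle}
b_1-b_2<\Big|\sum_{j\geq3}\partial_jh(0)\Big|<b_1+b_2.
\end{equation}

Near $0$ write $V$ as $z_1=g(z_2,\ldots,z_n)$, and put $g_j=\partial_jg(0)$. For $m=(m_4,\ldots,m_n)\in PSL(2,\C)^{n-3}$ near the identity, set
$$G_m(t)=g(0,t,m_4(t),\ldots,m_n(t))=\sum_kA_k(m)t^k.$$
The $A_k$ are holomorphic in $m$. If $m\in\Aut(\Delta)^{n-3}$, the function
$$(z_1,z_2,t)\mapsto h(z_1,z_2,t,m_4(t),\ldots,m_n(t))$$
satisfies (D) on $\Delta^3$. By \eqref{triangle} and continuity, $(G_m(0),0,0)$ is a polygonal zero of it. By Proposition~\ref{rational} and \eqref{K}, $G_m$ is a M\"obius map, and so
\begin{equation}\label{schw}
A_1(m)A_3(m)=A_2(m)^2.
\end{equation}
Since $\Aut(\Delta)^{n-3}$ is maximal totally real, \eqref{schw} holds for all complex $m$ near the identity.

Take $m_4(t)=t/(1-st)$ and $m_j(t)=c_jt$ for $j\geq5$, with $s$ near $0$ and $c_j$ near $1$. Comparing the coefficients of $s^2$ in \eqref{schw} gives
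$$\Big(g_3+g_4+\sum_{j\geq5}c_jg_j\Big)g_4=g_4^2.$$
This is a polynomial identity in the $c_j$, so $g_3g_4=0$. As $b_3>0$, we obtain $b_4=0$.

We have shown that at every polygonal zero exactly three of the $b_j$ are nonzero. Near $0$ these must be $b_1,b_2,b_3$. Hence $g$ is independent of $z_4,\ldots,z_n$. Proposition~\ref{rational}, applied to the slice with $m={\rm id}$, identifies $\{z_1=g(z_2,z_3)\}$ near $0$ with an image of $\K$.
\end{proof}

\subsection{Boundary values on $\K\times\Delta$}
We now exclude the products by taking limits on boundary components, in the manner of \cite{MT92}. In the model \eqref{K}, replace $w_1,w_2$ by the half plane coordinates
$$u_j=\frac{1+w_j}{1-w_j},\qquad j=1,2.$$
For $\lambda$ in the closure of the half disc $D=\Delta\cap\HH$, define functions on $\HH^3$ by
$$f_\lambda=-\frac1{u_1+\lambda}-\frac1{u_2+\lambda}-\frac\lambda4,\qquad\varphi_\lambda=\frac{f_\lambda-i}{f_\lambda+i}.$$
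They are holomorphic, since $\Im f_\lambda\geq-1/4$, and are independent of $w_3$.

\begin{Lem}\label{unique}
There is $\varepsilon\in(0,1)$ with the following property. If $\lambda\in(-\varepsilon,\varepsilon)$, and $F$ is holomorphic on $\HH^3$ with $|F|\leq1$ and $F=\varphi_\lambda$ on $\K$, then $F\equiv\varphi_\lambda$.
\end{Lem}

\begin{proof}
For real $\lambda,b$ and $a>0$, define $m\in\Aut(\HH)$ by
$$\frac1{m(u)+\lambda}=\frac a{u+\lambda}+b.$$
Let $I=(\R\cup\{\infty\})\setminus(-1,1)$. For $(\lambda,a,b)=(0,1,3)$ we have $|m|\leq1/2$ on $I$. Choose $\varepsilon\in(0,1)$ so that $m(I)\cap I=\emptyset$ whenever $|\lambda|,|a-1|,|b-3|<\varepsilon$.

Fix such parameters and put $(u_1,u_2)=(u,m(u))$. The condition $u_j\in I$ means $w_j\in[0,\infty]$, and this never holds for both $j=1,2$. So the bounded harmonic function $\arg w_1+\arg w_2$ of $u$ has only the boundary values $\pi$ and $2\pi$, apart from finitely many points, and takes each on an arc. It therefore lies strictly between $\pi$ and $2\pi$ on $\HH$. Thus $\psi(u)=1/(w_1w_2)$ maps $\HH$ into $\HH$, and $(u,m(u),\psi(u))\in\K$. Since $\psi$ has two distinct poles, it is not an automorphism.

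On this curve $f_\lambda=-(1+a)/(u+\lambda)-b-\lambda/4$, which is an automorphism of $\HH$. In suitable disc coordinates, the function $F(u,m(u),w_3)$ of $(u,w_3)$ therefore becomes a map $\Psi:\Delta^2\to\Delta$ with
$$\Psi(\zeta,\psi(\zeta))=\zeta,\qquad\psi(0)=0,\quad|\psi'(0)|<1.$$
At the origin, $|\partial_1\Psi|+|\partial_2\Psi|\leq1$ by the Schwarz lemma, and $\partial_1\Psi+\psi'(0)\partial_2\Psi=1$. Hence $\partial_1\Psi=1$ and $\partial_2\Psi=0$ there. By the Schwarz lemma again, $\Psi(\zeta,c\zeta)=\zeta$ for $|c|<1$, so $\Psi$ is independent of its second variable.

Consequently $F=\varphi_\lambda$ on $\{u_2=m(u_1)\}$. As $a$ and $b$ vary, these hypersurfaces cover an open subset of $\HH^3$.
\end{proof}

\begin{Pro}\label{fail}
For $n\geq4$, $\K\times\Delta^{n-3}$ is not an extension set.
\end{Pro}

\begin{proof}
On $\K$ we have $\arg w_1+\arg w_2=2\pi-\arg w_3>\pi$. So for some $j\in\{1,2\}$ we have $\Re w_j<0$, that is, $|u_j|<1$. For this $j$ and $\lambda\in D$,
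$$\Im\frac{-1}{u_j+\lambda}=\frac{\Im(u_j+\lambda)}{|u_j+\lambda|^2}>\frac{\Im\lambda}4.$$
Hence $|\varphi_\lambda|<1$ on $\K$. On the other hand, $|\varphi_\lambda|>1$ at points of $\HH^3$ where $|u_1|$ and $|u_2|$ are sufficiently large.

Suppose $\K\times\Delta^{n-3}$ is an extension set. Let $\chi:\Delta\to D$ be a Riemann map. For $r<1$, the function $\varphi_{\chi(rz_4)}$, written in disc coordinates, is holomorphic near $\overline\Delta{}^n$. Apply Lemma~\ref{analytic}, let $r\to1$ using Montel's theorem, and fix $z_5,\ldots,z_n$. We obtain a holomorphic function $F$ on $\HH^3\times D$ with $|F|\leq1$ and $F(\cdot,\lambda)=\varphi_\lambda$ on $\K$.

Let $\lambda\to\lambda_0\in(-\varepsilon,\varepsilon)$. By Lemma~\ref{unique}, every normal limit of $F(\cdot,\lambda)$ equals $\varphi_{\lambda_0}$. So for each $p\in\HH^3$, the holomorphic function $\lambda\mapsto F(p,\lambda)-\varphi_\lambda(p)$ tends to zero at every point of $(-\varepsilon,\varepsilon)$. By the reflection principle it vanishes identically. Thus $|\varphi_\lambda|\leq1$ on $\HH^3$ for $\lambda\in D$, a contradiction.
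\end{proof}

\section{Proof of Theorem~\ref{main}, Theorem~\ref{higher} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{main}]
Retracts have the extension property. So does $\K$, by Proposition~\ref{ext} for a triangle. Hence (3) implies (2), and clearly (2) implies (1).

Assume (1). Then $V$ is analytic by Lemma~\ref{analytic}. If $\dim V=3$, then $V=\Delta^3$. If $\dim V\leq1$, then $V$ is a retract by Proposition~\ref{curve}. If $\dim V=2$, take $h$ as in Lemma~\ref{smooth}. Either $h$ has no polygonal zero, and $V$ is a retract by Lemma~\ref{graph}, or $V$ is an image of $\K$ by Proposition~\ref{product}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{higher}]
Part (1) follows from Lemma~\ref{VT} and Proposition~\ref{ext}. In part (2), the case $\dim V=n$ is trivial and the case $\dim V\leq1$ is Proposition~\ref{curve}. If $\dim V=n-1$, the function $h$ of Lemma~\ref{smooth} has no polygonal zero, by Propositions~\ref{product} and~\ref{fail}. So Lemma~\ref{graph} applies.
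\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In its Harish-Chandra realization, the domain $\Omega$ is the open unit ball of a norm. By the polydisc theorem, it has a three dimensional linear section equal to $\Delta^3$ in suitable linear coordinates (see \cite{W72} for both facts). Extend the three coordinates to linear functionals of norm one by the Hahn--Banach theorem. This gives a retraction $\Pi:\Omega\to\Delta^3$.

Regard $\K$ as a closed surface in $\Omega$. If $F$ is a norm preserving extension of $f$ from $\K$ to $\Delta^3$, then $F\circ\Pi$ is one to $\Omega$. A retraction of $\Omega$ onto $\K$ would restrict to a retraction of $\Delta^3$ onto $\K$, contradicting Lemma~\ref{VT}.
\end{proof}

\begin{thebibliography}{LKMV95}

\bibitem[A90]{A90} J. Agler, \emph{On the representation of certain holomorphic functions defined on a polydisc}, Oper. Theory Adv. Appl. 48, Birkh\"auser, 1990, 47--66.

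\bibitem[ALY19]{ALY19} J. Agler, Z. Lykova and N. J. Young, \emph{Geodesics, retracts, and the norm-preserving extension property in the symmetrized bidisc}, Mem. Amer. Math. Soc. 258 (2019).

\bibitem[AM03]{AM03} J. Agler and J. E. McCarthy, \emph{Norm preserving extensions of holomorphic functions from subvarieties of the bidisk}, with an appendix by P. J. Thomas, Ann. of Math. 157 (2003), 289--312.

\bibitem[AM05]{AM05} J. Agler and J. E. McCarthy, \emph{Distinguished varieties}, Acta Math. 194 (2005), 133--153.

\bibitem[GHW08]{GHW08} K. Guo, H. Huang and K. Wang, \emph{Retracts in polydisk and analytic varieties with the $H^\infty$-extension property}, J. Geom. Anal. 18 (2008), 148--171.

\bibitem[HS81]{HS81} L. F. Heath and T. J. Suffridge, \emph{Holomorphic retracts in complex $n$-space}, Illinois J. Math. 25 (1981), 125--135.

\bibitem[Ka76]{Ka76} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

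\bibitem[K23]{K23} S.-Y. Kim, \emph{Rationality of proper holomorphic maps between bounded symmetric domains of the first kind}, arXiv preprint, 2023.

\bibitem[KM19]{KM19} \L. Kosi\'nski and J. E. McCarthy, \emph{Norm preserving extensions of bounded holomorphic functions}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem[KM20]{KM20} \L. Kosi\'nski and J. E. McCarthy, \emph{Extensions of bounded holomorphic functions on the tridisk}, Rev. Mat. Iberoam. 36 (2020).

\bibitem[KM]{KM} \L. Kosi\'nski and J. E. McCarthy, \emph{Carath\'eodory sets in the tridisk}, arXiv preprint.

\bibitem[KZ21]{KZ21} \L. Kosi\'nski and W. Zwonek, \emph{Extension property and universal sets}, Canad. J. Math. 73 (2021).

\bibitem[LKMV95]{LKMV95} M. S. Liv\v sic, N. Kravitsky, A. S. Markus and V. Vinnikov, \emph{Theory of commuting nonselfadjoint operators}, Kluwer, 1995.

\bibitem[M]{M} K. Maciaszek, \emph{On polynomial extension property in $N$-disc}, arXiv preprint.

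\bibitem[MT92]{MT92} N. Mok and I-H. Tsai, \emph{Rigidity of convex realizations of irreducible bounded symmetric domains of rank $\geq2$}, J. Reine Angew. Math. 431 (1992), 91--122.

\bibitem[PS14]{PS14} S. Pal and O. M. Shalit, \emph{Spectral sets and distinguished varieties in the symmetrized bidisc}, J. Funct. Anal. 266 (2014).

\bibitem[R69]{R69} W. Rudin, \emph{Function theory in polydiscs}, Benjamin, 1969.

\bibitem[W72]{W72} J. A. Wolf, \emph{Fine structure of Hermitian symmetric spaces}, in Symmetric Spaces, Marcel Dekker, 1972, 271--357.

\end{thebibliography}

\end{document}
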